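\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
{\theoremstyle{definition}\newtheorem{definition}{Definition}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\epsilon}
\title{The critical exponents of Furstenberg averages and the arithmetic Kakeya conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $(X,\mathcal B,\nu,T)$ be an ergodic system on a non-atomic probability space. For $f_i\in L^{p_i}$ consider the products $f_1(T^{a_1n}x)\cdots f_m(T^{a_mn}x)$. For every $m$ and all exponents we find the sharp power of $n$ governing the almost everywhere growth of these products and of their partial sums. It is given by a sum-difference constant $\Gamma$. We draw three consequences. The Furstenberg averages converge in measure for all such functions exactly when $\Gamma\le1$. With the M\"obius weight they converge almost everywhere when $\Gamma<1$, and can diverge almost everywhere when $\Gamma>1$. Finally, the arithmetic Kakeya conjecture is equivalent to a pointwise ergodic theorem.
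\end{abstract}

\section{Introduction}

The Furstenberg averages \cite{F} of the functions $f_1,\dots,f_m$ are
$$A_N(x)=\frac1N\sum_{n=1}^NF_n(x),\qquad F_n(x)=f_1(T^{a_1n}x)\cdots f_m(T^{a_mn}x).$$
Here $m\ge2$, the $a_i$ are distinct nonzero integers, and $T$ is an invertible measure preserving transformation of a standard probability space $(X,\mathcal B,\nu)$. We want to know how much integrability these averages require.

Let $1\le p_i\le\infty$, not all infinite, and put $\theta_i=1/p_i$ and $\Theta=\sum_i\theta_i=1/r$. Writing $H$ for Shannon entropy, define
$$\Gamma=\Gamma(\theta)=\sup_{U,V}\ \sum_{i=1}^m\theta_i\Big(1-\frac{H(U+a_iV)}{H(U)}\Big).$$
The supremum is over all pairs of integer valued random variables with finite range and $H(U)>0$.

\begin{theorem}\label{growth}
\emph{(a)} In every system, for all $f_i\in L^{p_i}$ and $\eps>0$, almost everywhere
$$F_n(x)=O\big(n^{\Gamma}(\log n)^{\Theta+\eps}\big),\qquad
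\sum_{n\le N}|F_n(x)|=O\big(N^{\max(1,\Gamma)}(\log N)^{\Theta+\eps}\big).$$
\emph{(b)} In every ergodic non-atomic system there are positive $f_i\in L^{p_i}$ such that almost everywhere
$$\limsup_{n\to\infty}\frac{\log F_n(x)}{\log n}=\Gamma,\qquad
\limsup_{N\to\infty}\frac{\log\sum_{n\le N}F_n(x)}{\log N}=\max(1,\Gamma).$$
\end{theorem}

For $m=2$, Bourgain \cite{B} proved almost everywhere convergence for bounded functions, and Lacey \cite{La} extended it to $p_i>1$, $\Theta<3/2$. Assani and Buczolich \cite{AB} showed that it fails on $L^1\times L^1$, because already the tail $F_n/n$ can be unbounded. In \cite{AB2} they showed that the tail tends to zero when $\Theta<2$. For $m=2$ one has $\Gamma=\max(\theta_1,\theta_2)$, so their counterexample belongs to the critical case $\Gamma=1$.

For $m\ge3$, Demeter, Tao and Thiele \cite{DTT} obtained the maximal inequality for $p_i>1$, $\Theta<3/2$, and Demeter \cite{D} proved divergence for exponents close to $1$. The closest predecessor of our work is Christ's paper \cite{C}. He used the sum-difference method of Katz and Tao \cite{KT1} to bound the trilinear case of the operator in (iv) below for some $p_1=p_2=p_3<3/2$.

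Our first consequence identifies the whole range of that operator, boundary included, for every $m$.

\begin{theorem}\label{measure}
The following are equivalent.
\begin{enumerate}
\item[(i)] $\Gamma\le1$.
\item[(ii)] In every system, $A_N$ converges in $L^r$ for all $f_i\in L^{p_i}$.
\item[(iii)] In some ergodic non-atomic system, $A_N$ converges in measure for all $f_i\in L^{p_i}$.
\item[(iv)] The operator $\int_0^1\prod_if_i(x+a_it)\,dt$ is bounded from $\prod_iL^{p_i}(\R)$ to $L^r(\R)$.
\end{enumerate}
\end{theorem}

The second is a pointwise ergodic theorem with the optimal range of exponents, up to its boundary. Let $\mu$ be the M\"obius function. Ter\"av\"ainen \cite{Te} proved part (a) below for $\Theta<1$, allowing also polynomial iterates.

\begin{theorem}\label{mobius}
\emph{(a)} If $\Gamma<1$, then in every system, for all $f_i\in L^{p_i}$ and $A\ge0$,
$$\frac{(\log N)^A}{N}\sum_{n\le N}\mu(n)F_n(x)\to0\quad\text{almost everywhere.}$$
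\emph{(b)} If $\Gamma>1$, then in every ergodic non-atomic system there are $f_i\in L^{p_i}$ for which $\frac1N\sum_{n\le N}\mu(n)F_n(x)$ is unbounded almost everywhere.
\end{theorem}

The third concerns the sum-difference exponent
$$\sigma=\sup_{U,V}\frac{H(U)}{\max_iH(U+a_iV)}.$$
We write $\sigma_m$ when $a_i=i$. The arithmetic Kakeya conjecture of Katz and Tao has the following entropy form, see Green and Ruzsa \cite{GR}. For each $\eps>0$ there are finitely many rational linear forms $L_j(U,V)$, none a multiple of $U$, such that $H(U)\le(1+\eps)\max_jH(L_j(U,V))$ for all real $U,V$ with finite range.

\begin{theorem}\label{kakeya}
The largest value of $\sum_i1/p_i$ for which $\Gamma\le1$ is exactly $\sigma/(\sigma-1)$. The arithmetic Kakeya conjecture is equivalent to the following statement. For every $K$ there are $m$ and exponents with $\sum_i1/p_i\ge K$ such that
$$\frac1N\sum_{n\le N}\mu(n)f_1(T^nx)f_2(T^{2n}x)\cdots f_m(T^{mn}x)$$
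converges almost everywhere, in every system, for all $f_i\in L^{p_i}$.
\end{theorem}

Katz and Tao \cite{KT2} proved the conjectured inequality with $1.6752$ in place of $1+\eps$. Hence $K=2.48$ is admissible, far beyond H\"older duality.

When $a_i=i$ and all $p_i=p$, we have $\Gamma=\gamma_m/p$, where $\gamma_m=\Gamma(1,\dots,1)$. So $\gamma_m$ is the critical exponent in Theorems \ref{measure} and \ref{mobius}.

\begin{theorem}\label{numbers}
We have $\gamma_2=1$, $\gamma_3\le19/13$, and
$$(\log2-o(1))\,\frac{m}{\log\log m}\le\gamma_m\le\frac m2.$$
\end{theorem}

Thus triple averages converge in $L^{p/3}$ for $p\ge19/13$, which is below $3/2$. On the other hand, the averages of length $m$ can diverge almost everywhere for $p$ as large as $cm/\log\log m$.

Two pointwise questions are not settled here. We do not prove that the \emph{unweighted} averages converge almost everywhere when $\Gamma<1$: Theorem \ref{growth} bounds them only by a power of $\log N$. Nor do we decide the pointwise behavior on the boundary $\Gamma=1$.

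The main new ingredient is Lemma \ref{improve}. A sum-difference inequality sees only one progression through each point, and the lemma makes it count all of them with no loss in the exponent.

We close with some notation. All random variables have finite range. We put $a=\max_i|a_i|$, $Y_i=U+a_iV$ and $\Z_P=\Z/P\Z$. Constants $C$ may depend on the $a_i$ and the $p_i$.

\section{Main Results}

All our theorems come from one finitary statement, Theorem \ref{finite}. Its second half uses the following notion.

\begin{definition}
Let $S\subset\N$, let $P$ be a prime and let $\eps>0$. An \emph{$S$-$P$-$\eps$-family} consists of $P$-periodic functions $\phi_1,\dots,\phi_m\ge0$ on $\Z$, of norm at most $1$ in $L^{p_i}(\Z_P)$ with normalized measure, with the following property. For every $x\in\Z$ there is $n\in S\cap[\sqrt P,P]$ such that
$$\prod_i\phi_i(x+a_in)\ge P^{\Gamma-\eps}.$$
\end{definition}

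We first record some properties of $\Gamma$. It is homogeneous of degree one in $\theta$, and
\begin{equation}\label{basic}
\max_i\theta_i\le\Gamma\le\Theta .
\end{equation}
For the lower bound take $U=-a_jV$. By definition,
\begin{equation}\label{sd}
(\Theta-\Gamma)H(U)\le\sum_i\theta_iH(Y_i).
\end{equation}
This also holds for $\Z^\ell$-valued variables, since for large $B$ the homomorphism $z\mapsto\sum_jz_jB^j$ is injective on the ranges of $U$ and the $Y_i$. By averaging, \eqref{sd} remains true when all entropies are conditioned on a further random variable.

The next lemma is a form of the leftover hash lemma \cite{ILL}.

\begin{lemma}\label{hash}
Let $P$ be prime and let $Z,W$ be random variables, where $Z$ takes values in $\Z^\ell$ that are distinct modulo $P$. Let $\pi:\Z^\ell\to\Z_P$ be a uniformly random homomorphism, independent of $(Z,W)$. Writing $p(z|w)=\PP(Z=z\mid W=w)$, we have
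$$H(\pi Z\mid W,\pi)\ge\E\min\Big\{\log\frac1{p(Z|W)},\ \log P\Big\}-\log2 .$$
\end{lemma}

\begin{proof}
The left side is the expectation of $-\log\sum_{z':\,\pi z'=\pi Z}p(z'|W)$. Fix $Z=z$ and $W=w$. Each $z'\ne z$ satisfies $\pi z'=\pi z$ with probability $1/P$, so the sum has mean at most $p(z|w)+1/P$. Apply Jensen's inequality in $\pi$.
\end{proof}

\begin{lemma}\label{improve}
For all integer valued $U,V$,
$$(\Theta-\Gamma)H(U)+\Gamma H(V\mid U)\le\sum_i\theta_iH(Y_i).$$
\end{lemma}

\begin{proof}
Put $h=H(V\mid U)$. By \eqref{sd} we may suppose $h>0$. Since $a_i\ne0$,
$$H(Y_i)\ge H(Y_i\mid U)=h.$$
Let $(\mathbf U,\mathbf V)$ consist of $\ell$ independent copies of $(U,V)$, and set $\mathbf Y_i=\mathbf U+a_i\mathbf V$. Choose a prime $P\in[e^{\ell h},2e^{\ell h}]$ and an independent uniformly random homomorphism $\pi:\Z^\ell\to\Z_P$.

The coordinates of our vectors lie in a fixed finite set, so Lemma \ref{hash} applies for large $\ell$. With the law of large numbers it gives
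$$H(\pi\mathbf Y_i\mid\pi)\ge\ell h-o(\ell),\qquad H(\pi\mathbf V\mid\mathbf U,\pi)\ge\ell h-o(\ell).$$
Let $R=(\pi,\pi\mathbf U,\pi\mathbf V)$. Since $\pi$ is a homomorphism, $R$ determines $\pi\mathbf Y_i$. Hence
$$H(\mathbf Y_i\mid R)\le H(\mathbf Y_i)-H(\pi\mathbf Y_i\mid\pi)\le\ell\,(H(Y_i)-h)+o(\ell).$$
On the other hand, $H(\pi\mathbf U,\pi\mathbf V\mid\pi)\le2\log P$, so
\begin{align*}
H(\mathbf U\mid R)&=H(\mathbf U)+H(\pi\mathbf V\mid\mathbf U,\pi)-H(\pi\mathbf U,\pi\mathbf V\mid\pi)\\
&\ge\ell\,(H(U)-h)-o(\ell).
\end{align*}
Apply \eqref{sd} conditionally on $R$, divide by $\ell$ and let $\ell\to\infty$. As $\Theta-\Gamma\ge0$, we obtain
$$(\Theta-\Gamma)(H(U)-h)\le\sum_i\theta_i(H(Y_i)-h),$$
which is the assertion.
\end{proof}

\begin{theorem}\label{finite}
\emph{(a)} For every interval $I$ of $N$ integers and all $\phi_i\ge0$ on $\Z$,
\begin{align}
\Big\|\max_{1\le n\le N}\prod_i\phi_i(x+a_in)\Big\|_{\ell^r(I)}&\le N^{\Gamma}\prod_i\|\phi_i\|_{\ell^{p_i}},\label{max}\\
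\Big\|\sum_{n=1}^N\prod_i\phi_i(x+a_in)\Big\|_{\ell^r(I)}&\le N^{\max(1,\Gamma)}\prod_i\|\phi_i\|_{\ell^{p_i}}.\label{sum}
\end{align}
\emph{(b)} Suppose $|S\cap[1,N]|=N^{1-o(1)}$, and let $\eps>0$. Then an $S$-$P$-$\eps$-family exists for every sufficiently large prime $P$.
\end{theorem}

We prove (a) in STEP 1 and (b) in STEP 2.

\subsection{STEP 1: The upper bounds\\ SUBSTEP 1a: From norms to entropies}

We use the duality between integral inequalities and entropy inequalities, as in \cite{CC}. For $x\in I$ let $\mathcal N(x)\subset\{1,\dots,N\}$, and put
$$\Sigma(x)=\sum_{n\in\mathcal N(x)}\prod_i\phi_i(x+a_in).$$
We may assume that $\Sigma$ is not identically zero on $I$. Define $U\in I$ and $V\in\mathcal N(U)$ by
$$\PP(U=x)=\frac{\Sigma(x)^r}{\|\Sigma\|_{\ell^r(I)}^r},\qquad
\PP(V=n\mid U=x)=\frac{\prod_i\phi_i(x+a_in)}{\Sigma(x)} .$$
Taking logarithms and expectations gives
$$\Theta H(U)=\log\|\Sigma\|_{\ell^r(I)}-\E\log\Sigma(U),$$
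$$H(V\mid U)=\E\log\Sigma(U)-\sum_i\E\log\phi_i(Y_i).$$
By Jensen's inequality, $\E\log\phi_i(Y_i)\le\log\|\phi_i\|_{\ell^{p_i}}-\theta_iH(Y_i)$; for $p_i=\infty$ this is trivial. Therefore
\begin{equation}\label{dual}
\log\frac{\|\Sigma\|_{\ell^r(I)}}{\prod_i\|\phi_i\|_{\ell^{p_i}}}\le\Theta H(U)+H(V\mid U)-\sum_i\theta_iH(Y_i).
\end{equation}

\subsection{SUBSTEP 1b: Conclusion of (a)}

By Lemma \ref{improve}, the right side of \eqref{dual} is at most
$$\Gamma H(U)+(1-\Gamma)H(V\mid U).$$
Both entropies lie in $[0,\log N]$. Taking $\mathcal N(x)=\{1,\dots,N\}$ gives \eqref{sum}. Taking for $\mathcal N(x)$ a single maximizing $n$ makes $H(V\mid U)=0$ and gives \eqref{max}.

\subsection{STEP 2: Construction of the families\\ SUBSTEP 2a: Typical sets}

Choose $U,V$ such that $u=H(U)>0$ and $y_i=H(Y_i)$ satisfy $\sum_i\theta_i(1-y_i/u)>\Gamma-\eps$. Then choose $0<\delta<u$ so small that
\begin{equation}\label{delta}
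\sum_i\theta_i\Big(1-\frac{y_i+\delta}{u-\delta}\Big)>\Gamma-\eps .
\end{equation}
For a large prime $P$ put $\ell=\lceil(\log P)/(u-\delta)\rceil$, and take $\ell$ independent copies $(\mathbf U,\mathbf V)$ of $(U,V)$. Let $\mathcal Y_i\subset\Z^\ell$ be the set of values which $\mathbf U+a_i\mathbf V$ takes with probability at least $e^{-\ell(y_i+\delta)}$. Then
$$|\mathcal Y_i|\le e^{\ell(y_i+\delta)}.$$

By the law of large numbers, with probability at least $1/2$ we have $\mathbf U+a_i\mathbf V\in\mathcal Y_i$ for all $i$, while $\mathbf U$ takes a value of probability at most $e^{-\ell(u-\delta)}/2\le1/(2P)$. At least $P$ values of $\mathbf U$ occur on this event. So we can select a set $\mathcal U$ of $(P+1)/2$ values of $\mathbf U$, and vectors $v(z)\in\Z^\ell$ for $z\in\mathcal U$, such that
$$z+a_iv(z)\in\mathcal Y_i\qquad(z\in\mathcal U,\ 1\le i\le m).$$

\subsection{SUBSTEP 2b: Projection to $\Z_P$}

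View $S_P=S\cap[\sqrt P,P]$ as a subset of $\Z_P$. Its density is $\kappa=P^{-o(1)}$. Choose a homomorphism $\pi:\Z^\ell\to\Z_P$ and an element $\tau\in\Z_P$, uniformly and independently. Call $z\in\mathcal U$ \emph{good} if
$$\pi z\ne\pi z'\ \text{ for all }z'\in\mathcal U\setminus\{z\},\qquad\text{and}\qquad\pi v(z)+\tau\in S_P.$$

For large $P$ the elements of $\mathcal U$ are distinct modulo $P$, so the first condition has probability at least $1/2$. Given $\pi$, the second has probability $\kappa$. Hence, for some $\pi$ and $\tau$, the image $E\subset\Z_P$ of the good elements satisfies $|E|\ge\kappa P/4$.

If $z$ is good, $x=\pi z$, and $n\in S_P$ represents $\pi v(z)+\tau$, then
\begin{equation}\label{line}
x+a_in\in\pi\mathcal Y_i+a_i\tau\qquad(1\le i\le m).
\end{equation}

\subsection{SUBSTEP 2c: Conclusion of (b)}

Take $\lceil8\kappa^{-1}\log P\rceil$ independent random translates of $E$. A given point is missed by all of them with probability at most $P^{-2}$. So there is a set $D\subset\Z_P$ with $|D|=P^{o(1)}$ and $E+D=\Z_P$. Put
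$$G_i=\pi\mathcal Y_i+a_i\tau+D,\qquad\phi_i=(P/|G_i|)^{\theta_i}\mathbf 1_{G_i}.$$
Each $\phi_i$ has norm $1$ in $L^{p_i}(\Z_P)$, and
$$|G_i|\le P^{(y_i+\delta)/(u-\delta)+o(1)}.$$
By \eqref{line}, for every $x\in\Z_P$ there is $n\in S_P$ with $x+a_in\in G_i$ for all $i$. By \eqref{delta}, the product $\prod_i\phi_i(x+a_in)$ is then at least $P^{\Gamma-\eps}$ when $P$ is large. This proves Theorem \ref{finite}. \qed

\subsection{Deriving Theorem \ref{growth} from Theorem \ref{finite}}

For (a) we use Calder\'on's transference. Fix $x$ and apply \eqref{sum} with $I=\{1,\dots,N\}$ and $\phi_i(k)=|f_i(T^kx)|\mathbf 1_{|k|\le(a+1)N}$. Raise to the power $r$, integrate in $x$, and use H\"older's inequality with the exponents $p_i/r$. This yields
\begin{equation}\label{erg}
\Big\|\sum_{n\le N}|F_n|\Big\|_r\le CN^{\max(1,\Gamma)}\prod_i\|f_i\|_{p_i}.
\end{equation}
In the same way \eqref{max} gives $\|\max_{n\le N}|F_n|\|_r\le CN^\Gamma\prod_i\|f_i\|_{p_i}$. Since $r(\Theta+\eps)>1$, Chebyshev's inequality and the Borel--Cantelli lemma along $N=2^k$ prove (a).

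For (b), let $S$ be any set as in Theorem \ref{finite}(b). Choose primes $P_j\ge2^{mj^2}$ for which there are $S$-$P_j$-$(1/j)$-families $(\phi_{i,j})_i$. An ergodic non-atomic system is aperiodic. By Rokhlin's lemma there is a tower of measure at least $1-2^{-j-1}$, with base $B_j$, whose height $K_j\ge2^{j+2}aP_j$ is a multiple of $P_j$. Define
$$f_{i,j}(T^kx)=\phi_{i,j}(k)\qquad(x\in B_j,\ 0\le k<K_j),$$
and $f_{i,j}=0$ off the tower. Then $\|f_{i,j}\|_{p_i}\le1$, so
$$f_i=1+\sum_{j\ge1}2^{-j}f_{i,j}\in L^{p_i}.$$

Let $X_j$ be the union of the levels $aP_j\le k<K_j-aP_j$. Then $\nu(X_j)\ge1-2^{-j}$, and for every $x\in X_j$
\begin{equation}\label{big}
F_n(x)\ge2^{-jm}P_j^{\Gamma-1/j}\ge P_j^{\Gamma-2/j}\quad\text{for some }n\in S\cap[\sqrt{P_j},P_j].
\end{equation}
Almost every $x$ lies in all but finitely many $X_j$. As $\Gamma>0$, it follows that
\begin{equation}\label{alongS}
\limsup_{n\in S,\ n\to\infty}\frac{\log F_n(x)}{\log n}\ge\Gamma\quad\text{almost everywhere.}
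\end{equation}
Also $F_n\ge1$ for all $n$. Together with (a), this proves (b). \qed

\subsection{Deriving Theorem \ref{measure}}

Assume (i). By \eqref{erg} the multilinear operators $A_N$ are uniformly bounded from $\prod_iL^{p_i}$ to $L^r$. For bounded functions they converge in $L^2$, by the theorem of Host and Kra \cite{HK} and Ziegler \cite{Z}, and hence in $L^r$. Approximation by bounded functions gives (ii), and (ii) implies (iii).

If $\Gamma>1$, the functions in \eqref{big} satisfy $A_{P_j}\ge P_j^{\Gamma-1-2/j}$ on $X_j$. So (iii) implies (i).

To get (iv) from (i), partition $\Z$ into intervals of length $N$. On each of them apply \eqref{sum} to the restrictions of the $\phi_i$ to its $aN$-neighborhood, and sum using H\"older's inequality. We obtain
$$\Big\|\frac1N\sum_{n\le N}\prod_i\phi_i(x+a_in)\Big\|_{\ell^r(\Z)}\le C\prod_i\|\phi_i\|_{\ell^{p_i}}.$$
Take $\phi_i(k)=f_i(k/N)$ and let $N\to\infty$. This proves (iv) for nonnegative continuous functions of compact support. Monotone convergence extends it to nonnegative lower semicontinuous functions, and majorization extends it to all functions.

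Conversely, take an $\N$-$P$-$\eps$-family and set
$$f_i(y)=\mathbf 1_{|y|\le a+1}\max\{\phi_i(k):|k-Py|\le a+1\}.$$
Then $\|f_i\|_{p_i}\le C$. For $x\in[0,1]$, let $n$ be the integer which the family provides for $\lfloor Px\rfloor$. For $t\in[(n-1)/P,n/P]$ the product $\prod_if_i(x+a_it)$ is at least $P^{\Gamma-\eps}$. So the operator in (iv) is at least $P^{\Gamma-\eps-1}$ on $[0,1]$, and (iv) forces $\Gamma\le1$. \qed

\subsection{Deriving Theorem \ref{mobius}}

For (b), let $S$ be the set of squarefree integers. If the weighted averages were bounded at $x$, we would have $F_n(x)=O(n)$ along $S$. For $\Gamma>1$ this contradicts \eqref{alongS}.

For (a) we need one fact about $\mu$. Leng \cite{Le}, using the inverse theorem of Leng, Sah and Sawhney \cite{LSS}, proved that the normalized Gowers norms satisfy
$$\|\mu\|_{U^{m+1}[N]}=O_L\big((\log N)^{-L}\big)\quad\text{for every }L.$$
We also use the generalized von Neumann inequality (see \cite{GW}). For a prime $P$ and functions on $\Z_P$ bounded by $1$, it reads
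$$\Big|\E_{k,n\in\Z_P}\,w(n)g_0(k)\prod_{i=1}^mg_i(k+a_in)\Big|\le\|w\|_{U^{m+1}(\Z_P)}.$$
Apply it along an orbit, with $4(a+1)N\le P\le8(a+1)N$, $w=\mu\mathbf 1_{[1,N]}$, and $g_0$ a suitable unimodular function on $[1,N]$, extended by zero. After integrating over $X$ we get, for bounded functions $g_i$ on $X$,
\begin{equation}\label{decay}
\Big\|\frac1N\sum_{n\le N}\mu(n)\prod_ig_i\circ T^{a_in}\Big\|_1\le C_L(\log N)^{-L}\prod_i\|g_i\|_\infty .
\end{equation}

Put $s=1/\Gamma>1$ and $q_i=p_i/s$. Then $q_i\ge1$ by \eqref{basic}, and $\Gamma(s\theta)=1$. So \eqref{erg} holds with the exponents $q_i$, $r/s$ and the factor $N$.

Let $B$ be a constant to be chosen. For $2^{k-1}<N\le2^k$ write
$$f_i=g_{i,k}+b_{i,k},\qquad g_{i,k}=f_i\mathbf 1_{|f_i|\le k^B}.$$
If $p_i<\infty$, then $\|b_{i,k}\|_{q_i}\le k^{-B(s-1)}\|f_i\|_{p_i}^s$. If $p_i=\infty$, then $b_{i,k}=0$ for large $k$.

Replacing every $f_i$ by $g_{i,k}$ changes the weighted average, for each $N$ in this range, by at most
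$$E_k=2^{1-k}\sum_{j=1}^m\sum_{n\le2^k}|b_{j,k}\circ T^{a_jn}|\prod_{i\ne j}|f_i\circ T^{a_in}|.$$
By \eqref{erg}, $\|E_k\|_{r/s}=O(k^{-B(s-1)})$. Fix $B$ so large that $\sum_k\|k^AE_k\|_{r/s}^{r/s}<\infty$. Then $k^AE_k\to0$ almost everywhere.

It remains to treat the sums
$$W_{k,N}=\sum_{n\le N}\mu(n)\prod_ig_{i,k}\circ T^{a_in}.$$
Put $B'=mB+A+1$. For large $k$, choose a set $\mathcal G_k$ of $O(k^{B'})$ integers in $(2^{k-1},2^k]$ such that every integer of this interval is within $2^kk^{-B'}$ of $\mathcal G_k$. Each term of $W_{k,N}$ is at most $k^{mB}$ in modulus. So moving $N$ to $\mathcal G_k$ changes $k^A2^{-k}W_{k,N}$ by at most $1/k$. Finally, by \eqref{decay},
$$\sum_k\sum_{N\in\mathcal G_k}\|k^A2^{-k}W_{k,N}\|_1\le C_L\sum_kk^{A+B'+mB-L},$$
which is finite for large $L$. Hence $k^A2^{-k}\max_{2^{k-1}<N\le2^k}|W_{k,N}|\to0$ almost everywhere. \qed

\subsection{Deriving Theorem \ref{kakeya}}

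Let $\mathcal V\subset[0,\infty)^m$ be the closure of the set of vectors $(H(Y_i)/H(U))_i$. Take $k$ independent copies of one pair $(U,V)$ and $l$ of another pair $(U',V')$, and embed the result in $\Z$ as after \eqref{sd}. This produces the convex combination of the two vectors with weights in the ratio $kH(U):lH(U')$. So $\mathcal V$ is convex.

For a probability vector $w$ we have
$$\Gamma(w)=1-\inf_{v\in\mathcal V}\langle w,v\rangle\ \ge\ 1-\inf_{v\in\mathcal V}\max_iv_i=1-\frac1\sigma .$$
The open convex set $\{v:\max_iv_i<1/\sigma\}$ misses $\mathcal V$. A separating functional has nonnegative coefficients. After normalization it is a probability vector $w$ with $\langle w,v\rangle\ge1/\sigma$ on $\mathcal V$. Thus $\min_w\Gamma(w)=1-1/\sigma$, and this number is positive by \eqref{basic}.

By homogeneity, the largest $\Theta$ with $\Gamma(\theta)\le1$ is $\sigma/(\sigma-1)$. The maximizer has $\theta_i\le1$ by \eqref{basic}, so it corresponds to exponents $p_i\ge1$.

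By Theorem \ref{mobius}, the ergodic statement is therefore equivalent to the unboundedness of $\sigma_m/(\sigma_m-1)$. As $\sigma_m$ is nonincreasing, this means $\sigma_m\to1$.

It remains to see that $\sigma_m\to1$ is the conjecture. Finitely many real numbers generate a group isomorphic to some $\Z^\ell$, so real and integer variables give the same entropy inequalities. Hence $\sigma_m\to1$ implies the conjecture. Conversely, each form $L_j$ is a multiple of $V+\alpha_jU$ with $\alpha_j$ rational. Substitute $V=cU+MV'$, where $c$ and then $M$ are integers chosen so that all $M/(\alpha_j+c)$ are positive integers. Every $L_j$ becomes a multiple of some $U+iV'$ with $i\in\N$, so $\sigma_m\le1+\eps$ for large $m$. \qed

\subsection{The estimates of Theorem \ref{numbers}}

Write $u=H(U)$ and $y_i=H(Y_i)$. Any two of the $Y_i$ determine $U$, so
\begin{equation}\label{pairs}
u\le y_i+y_j\qquad(i\ne j).
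\end{equation}
Averaging over pairs gives $\gamma_m\le m/2$. Together with \eqref{basic}, inequality \eqref{pairs} also gives $\Gamma=\max(\theta_1,\theta_2)$ for $m=2$, and so $\gamma_2=1$.

\medskip
\noindent\emph{The lower bound.} We adapt the quadratic residue construction of \cite{GR}. Let $q$ be the product of the odd primes up to $z=\log m\,\log\log m$. Let $U$ be uniform on $\{0,\dots,mq-1\}$, and define $V\in\{0,\dots,q-1\}$ by $V\equiv U^2\pmod q$.

Then $0\le Y_i<2mq$. For each prime $p\mid q$ not dividing $i$, the variable $Y_i$ occupies $(p+1)/2$ residue classes modulo $p$. At least $m(1-1/p)$ of the indices $i\le m$ are prime to $p$. By the Chinese remainder theorem and the prime number theorem,
$$\sum_{i=1}^m(u-y_i)\ge m\sum_{p\mid q}\Big(1-\frac1p\Big)\log\frac{2p}{p+1}-m\log2=(\log2+o(1))\frac{mz}{\log z}.$$
Since $u=\log(mq)\sim z$ and $\log z\sim\log\log m$, the lower bound follows.

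\medskip
\noindent\emph{The bound for $\gamma_3$.} We use a chain argument of the kind introduced in \cite{KT1} and used in \cite{C}. We claim that for $a_i=i$,
\begin{equation}\label{chain}
14u\le10y_1+7y_2+10y_3 .
\end{equation}
We can realize $V$ as $\Phi(U)$, where $\Phi$ is a random function independent of $U$. Conditioning on $\Phi$ preserves $u$ and does not increase the $y_i$. So we may assume that $V$ is a function of $U$.

Take two copies of $(U,V)$ that have the same value of $Y_1$ and are conditionally independent given it. Let $v=(\alpha,\beta,\beta')$ consist of this common value and the two values of $Y_3$. Then $H(v)=2u-y_1$. Each of $\alpha+\beta$ and $\alpha+\beta'$ is distributed as $2Y_2$. Moreover, $3\alpha-\beta$ equals $2U$ for the first copy, and hence determines $\alpha$. Put
$$\rho_1(v)=(\alpha+\beta,\beta'),\qquad\rho_2(v)=(\beta,\alpha+\beta'),\qquad\rho_3(v)=(\beta,\beta').$$

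Form a Markov chain $v_0,\dots,v_7$ of copies of $v$, with $v_j=(\alpha_j,\beta_j,\beta_j')$. At step $j$ we resample $v$ conditionally on $\rho(v_j)=\rho(v_{j-1})$, where $\rho$ runs through $\rho_1,\rho_2,\rho_3,\rho_1,\rho_3,\rho_1,\rho_3$. The chain rule gives
\begin{equation}\label{lower}
H(v_0,\dots,v_7)\ge8H(v)-4(y_2+y_3)-6y_3 .
\end{equation}

Consider two realizations of the chain with the same $v_0$, the same $\alpha_j$ for $j=2,4,6$, and the same $\alpha_j+\beta_j'$ for $j=3,5,7$. The kernels of $\rho_1,\rho_2,\rho_3$ are spanned by $(1,-1,0)$, $(1,0,-1)$ and $(1,0,0)$, respectively. Solving step by step, we find that the differences of the two realizations at $j=1,\dots,7$ are a common multiple $t$ of
\begin{gather*}
(-1,1,0),\quad(0,1,-1),\quad(1,1,-1),\quad(0,2,-1),\\
(1,2,-1),\quad(0,3,-1),\quad(1,3,-1).
\end{gather*}
So $3\alpha_7-\beta_7$ is the same in both realizations. It determines $\alpha_7$, whence $t=0$.

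Thus $v_0$ and these six values determine the chain, and
$$H(v_0,\dots,v_7)\le H(v)+3y_1+3y_2 .$$
Comparison with \eqref{lower} gives \eqref{chain}. Adding $3u\le3(y_1+y_2)$ and $3u\le3(y_2+y_3)$, we get $20u\le13(y_1+y_2+y_3)$. Therefore $\gamma_3\le3-20/13=19/13$. \qed

\end{document}
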